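\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\bF{\mathbb{F}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\fX{\mathfrak{X}}
\def\fU{\mathfrak{U}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
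\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rk}{rk}

\title[Cohomology of an $\bF_\ell$-sheaf on a rigid polyannulus]{Localization and positivity for the cohomology of an $\bF_{\ell}$-sheaf on a rigid polyannulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth rigid space of dimension $d$, finite over a polyannulus, over an algebraically closed non-archimedean field of residue characteristic different from $\ell$. Let $\cF$ be a lisse sheaf of $\bF_\ell$-modules on $X$, with arbitrary wild ramification. We show that, after a twist by the generic Kummer character, the cohomology of $\cF$ is concentrated in degree $d$ and is canonically the direct sum of local terms attached to finitely many polyradii. The signed Euler characteristics of $\cF$ over the sub-polyannuli are therefore the values of a positive measure with finite support. On an annulus, this measure is the second derivative of the Swan conductor function, so that the theorem extends the cohomological form of its convexity to every dimension. We deduce a sign theorem and a projectivity theorem for nearby cycles in any relative dimension, a Hasse--Arf property, and a grading of the Mellin transform of Gabber and Loeser which is compatible with convolution.
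\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
Let $C$ be a complete algebraically closed non-archimedean field, of any characteristic, $v:C^\times\to\bR$ its valuation, $\Gamma=v(C^\times)$ its value group and $k$ its residue field. Let $\Lambda$ be a finite field whose characteristic $\ell$ is invertible in $k$.

A lisse sheaf of $\Lambda$-modules on an annulus has a Swan conductor at each radius. The way it varies was studied by L\"utkebohmert \cite{Lut}, Huber \cite{Hub01}, Ramero \cite{Ram} and Bah \cite{Bah20, Bah22}: it is a convex piecewise linear function with integer slopes. In \cite{Bah22}, the difference of two slopes is realized as an Euler characteristic of nearby cycles, and convexity is obtained by determining the sign of the latter. The cohomological content of the theory is thus the following: minus the Euler characteristic, seen as a function of the sub-annulus, is a positive measure carried by finitely many radii.

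The proof of the sign in \textit{loc. cit.} rests on an inequality of T. Saito which is special to curves. In this paper, we prove the above statement in every dimension. We also show that it comes from a decomposition of the cohomology itself.

\subsection{}\label{Intro-Def}
Let $T$ be the analytification of $\bG_{m,C}^n$, with coordinates $\xi_1,\ldots,\xi_n$. A \textit{polytope} is a bounded subset $P$ of $\bR^n$ defined by finitely many inequalities $\langle m,x\rangle\geq c$, with $m\in\bZ^n$ and $c\in\Gamma$. The corresponding inequalities $v(\xi^m)\geq c$ define an affinoid open subset $T_P$ of $T$, which we call a \textit{polyannulus}. A \textit{polyhedron} $Q$ is a finite union of polytopes, and $T_Q$ is the union of their polyannuli. Given $f:X\to T$, we put $X_Q=f^{-1}(T_Q)$. A point $x\in\Gamma^n$ is a polytope, and $T_x$ is a product of $n$ circles.

The covers $\xi\mapsto\xi^{\ell^a}$ of $T$ define a local system $\cL$ of rank one over the ring $R=\Lambda[[\bZ_\ell^n]]$. Let $E$ be the field of fractions of $R$. The \textit{generic cohomology} of a sheaf $\cF$ on $X$ is
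\begin{equation}
V^i(X,\cF)=H^i(X,\cF\otimes f^*\cL)\otimes_RE,
\end{equation}
and $V^i_c(X,\cF)$ is its analog with compact supports; see \ref{Mellin} for the precise definition. The alternating sum of the dimensions of the $V^i(X,\cF)$ is the ordinary Euler characteristic $\chi(X,\cF)$. Here is our main result.

\begin{thm}[{cf. \ref{Main}}]\label{Intro-Main}
Let $P$ be a polytope, $X$ a smooth rigid space of pure dimension $d$, $f:X\to T_P$ a finite morphism and $\cF$ a lisse sheaf of $\Lambda$-modules on $X$. Let $Q\subset P$ be a polyhedron.
\begin{itemize}
\item[(i)] The map $V^i_c(X_Q,\cF)\to V^i(X_Q,\cF)$ is an isomorphism for all $i$, and both sides vanish for $i\neq d$.
\item[(ii)] The space $V^d(X_x,\cF)$ vanishes for all but finitely many $x\in\Gamma^n$, and restriction induces an isomorphism
\begin{equation}\label{Intro-Main-1}
V^d(X_Q,\cF)\xrightarrow{\sim}\bigoplus_{x\in Q\cap\Gamma^n}V^d(X_x,\cF).
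\end{equation}
\end{itemize}
In particular, putting $\mu(x)=\dim_EV^d(X_x,\cF)$, we have
\begin{equation}\label{Intro-Main-2}
(-1)^d\chi(X_Q,\cF)=\sum_{x\in Q\cap\Gamma^n}\mu(x).
\end{equation}
This integer is nonnegative and nondecreasing in $Q$.
\end{thm}

\noindent When $C$ has characteristic $0$, we prove the same statement for every Zariski-constructible perverse sheaf on $T_P$. No assumption is made on the ramification of $\cF$ or on the reduction of $X$. On an annulus, $\mu(x)$ is the jump at $x$ of the slope of the Swan conductor function \eqref{Dimension-One}.

The other ancestor of Theorem \ref{Intro-Main} is the theorem of Gabber and Loeser \cite{GL} on perverse sheaves on an algebraic torus, from which we borrow the generic twist. Applied over $k$ to nearby cycles, their theorem accounts for the sign of each single term $\chi(X_x,\cF)$. The new point is that these terms exhaust the cohomology, although the $X_x$ are disjoint and far from covering $X$. In residue characteristic $0$, numerical and motivic formulas in terms of the fibers of the tropicalization map are found in \cite{KS, NP}. The Euler characteristics of tropical varieties themselves are studied by Hodge theory in \cite{HSWW}. We are not aware of an earlier version of the splitting \eqref{Intro-Main-1}, or of the sign of \eqref{Intro-Main-2} for wildly ramified sheaves when $d>1$.

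\subsection{}
Our first application concerns nearby cycles. For $d=1$, it gives back the sign and projectivity statements of \cite[5.7, 5.10]{Bah22} and \cite[\S 3.2]{Ram} at points lying over a node. This is the case which yields convexity.

\begin{thm}[{cf. \ref{Nearby-Sign}, \ref{Projective}}]\label{Intro-Nearby}
Let $\fX$ be an affine formal scheme of finite presentation over $\cO_C$ whose generic fiber $X$ is smooth of pure dimension $d$, and $y$ a closed point of $\fX$. Assume that a nonzero element of $\m_C$ is a product of functions $f_0,\ldots,f_n$ on $\fX$ whose only common zero is $y$.
\begin{itemize}
\item[(i)] For every lisse sheaf $\cF$ on $X$, we have $(-1)^d\chi(R\Psi(\cF)_y)\geq0$.
\item[(ii)] For every torsor $\phi:Y\to X$ under a finite group $G$, the class $(-1)^d[R\Psi(\phi_*\bF_\ell)_y]$ is the reduction modulo $\ell$ of the class of an actual projective $\bZ_\ell[G]$-module.
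\end{itemize}
\end{thm}

\noindent The assumption holds near any point of a formal scheme which is finite over a strictly semi-stable one and lies over a zero-dimensional stratum. The module in (ii) is a direct sum of projective modules $\Sw_x$ indexed by the interior points of a simplex. We also prove a Hasse--Arf property \eqref{Hasse-Arf}: for sheaves defined over a field with value group $\bZ$ and algebraically closed residue field of characteristic exponent $p$, the vector $\mu(x)x$ lies in $\bZ[1/p]^n$.

The second application is to algebraic sheaves. For $x\in\Gamma^n$, let $R\Psi_x$ be the nearby cycles functor for the smooth formal model of $T_x$, whose special fiber is $\bG^n_{m,k}$.

\begin{thm}[{cf. \ref{Algebraic}}]\label{Intro-Algebraic}
For every $\cF\in D^b_c(\bG^n_{m,C},\Lambda)$, the generic cohomology of $\cF$ has a canonical grading by $\Gamma^n$, compatible with convolution. Its piece of degree $x$ is isomorphic to the generic cohomology of $R\Psi_x(\cF)$. In particular,
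\begin{equation}
\chi(\bG^n_{m,C},\cF)=\sum_{x\in\Gamma^n}\chi(\bG^n_{m,k},R\Psi_x(\cF)).
\end{equation}
Almost all terms of this sum vanish, and they are all nonnegative if $\cF$ is perverse.
\end{thm}

\subsection{}
The splitting holds for any quasi-compact smooth $X$ and any morphism $X\to T$ \eqref{Localization}, and we prove it one coordinate at a time. A unit $g$ on $X$ can be turned into a smooth morphism to an annulus without changing $v(g)$: replace $X$ by its product with a disc, and $g$ by $g(1+\varpi w)$. Huber's constructibility theorem then reduces the study of the slices $v(g)=c$ to the case of curves. It follows that, for all but finitely many $c$, the cohomology of the slice stays bounded in the tower $g^{1/\ell^a}$. Such a slice has no generic cohomology. Cutting $X$ along these slices, the Mayer--Vietoris sequence degenerates into a direct sum.

Two things are not done here. In positive characteristic, we do not treat arbitrary Zariski-constructible complexes. For $n>1$, we express $\mu(x)$ through nearby cycles, but not through Abbes--Saito invariants as is done in \cite{Bah22} for $n=1$.

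\subsection{}
Section \ref{Notations} lists the results on \'etale cohomology that we use. Generic cohomology is defined in \S\ref{Section-Mellin} and the splitting is proved in \S\ref{Section-Localization}. Section \ref{Section-Positivity} contains the proofs of Theorems \ref{Intro-Main} and \ref{Intro-Nearby}, and the last section that of Theorem \ref{Intro-Algebraic}.

\section{Notations and Conventions}\label{Notations}

\subsection{}
We keep the notation of the introduction, with $n\geq1$. We denote by $\cO_C$ the valuation ring of $C$ and by $\m_C$ its maximal ideal. We fix an isomorphism $\bZ_\ell(1)\cong\bZ_\ell$ and omit Tate twists. A \textit{rigid space} is a separated adic space locally of finite type over $\Spa(C,\cO_C)$, and $R\Gamma_c$ is the cohomology with compact supports of \cite{Hub96}. Formal schemes are of finite presentation over $\cO_C$, and $\fX_k$ is the special fiber of $\fX$. The \textit{total dimension} of a complex of vector spaces is the sum of the dimensions of its cohomology groups.

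\subsection{}\label{Facts}
We use the following theorems.
\begin{itemize}
\item[(a)] (\textit{Constructibility}.) If $g$ is a smooth quasi-compact morphism of rigid spaces and $\cF$ is lisse, the sheaves $R^ig_!\cF$ are constructible in the sense of Huber \cite[6.2.2]{Hub96}. On a quasi-compact rigid space, such sheaves form an abelian subcategory, and each of them is a quotient of some $h_!\Lambda$, with $h$ \'etale of affinoid source \cite[\S 2.7]{Hub96}.
\item[(b)] (\textit{Duality}.) If $X$ is smooth, quasi-compact and of pure dimension $d$, and $\cF$ is lisse, then $H^i(X,\cF)$ is dual to the finite-dimensional space $H^{2d-i}_c(X,\cF^\vee)$. Restriction to a quasi-compact open subset is dual to extension by zero \cite[\S 7.5]{Hub96}.
\item[(c)] (\textit{Artin vanishing}.) If $X$ is affinoid and $\cF$ is lisse, then $H^i(X,\cF)=0$ for $i>\dim X$. See \cite{Han}, \cite[7.3]{BM} and \cite[1.10]{GZ}.
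\item[(d)] (\textit{Nearby cycles}.) Let $\lambda$ be the specialization morphism of a formal scheme $\fX$ and $R\Psi=R\lambda_*$. If $\cF$ vanishes on $\lambda^{-1}(Z)$, for a closed subset $Z$ of $\fX_k$, then $R\Psi(\cF)$ vanishes on $Z$ \cite[3.5.8--3.5.11]{Hub96}. If $\cF$ is lisse, then $R\Psi(\cF)$ is bounded and constructible \cite[1.1.2]{Ber15}.
\item[(e)] (\textit{Perverse sheaves}.) Let $C$ have characteristic $0$. On a quasi-compact rigid space, the bounded Zariski-constructible complexes form the thick subcategory generated by the direct images of constant sheaves under finite morphisms \cite[3.6]{BH}. They carry a perverse t-structure, for which finite direct images and $R\Psi$ are t-exact \cite[4.2]{BH}.
\end{itemize}

\begin{defi}\label{Admissible}
A complex of $\Lambda$-modules on a quasi-compact rigid space $X$ is \textit{admissible} if it lies in the thick triangulated subcategory generated by the $Rh_*\cG$, where $h:Y\to X$ is proper, $Y$ is smooth and $\cG$ is lisse.
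\end{defi}

\subsection{}\label{Admissible-Properties}
Admissibility is preserved by proper direct images and by restriction to quasi-compact open subsets. If $\cF$ is admissible, then $R\Gamma(X,\cF)$ and $R\Gamma_c(X,\cF)$ have finite total dimension, by \ref{Facts}(b). Its nearby cycles on any formal model are constructible: extend $h$ to formal models and apply \ref{Facts}(d).

In characteristic $0$, every bounded Zariski-constructible complex is admissible. By \ref{Facts}(e), it is enough to see this for the constant sheaf on a reduced $X$. Take a resolution of singularities $h:X'\to X$ \cite[5.2.2]{Tem}, which is an isomorphism outside a nowhere dense closed subspace $Z$. The distinguished triangle
\begin{equation}
\Lambda_X\to Rh_*\Lambda_{X'}\oplus\Lambda_Z\to Rh_*\Lambda_{h^{-1}(Z)}
\end{equation}
gives the claim by induction on the dimension.

\section{The Mellin transform}\label{Section-Mellin}

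\subsection{}\label{Mellin}
We write $R=\Lambda[[\bZ_\ell^n]]=\Lambda[[u_1,\ldots,u_n]]$, where the $1+u_i$ are the standard generators of $\bZ_\ell^n$. For an open ideal $\fa$ of $R$, the Kummer covers define a lisse sheaf $\cL_\fa$, free of rank one over $R/\fa$. It is defined on $T$, and on $\bG_m^n$ over $C$, $\cO_C$ and $k$. It is an iterated extension of constant sheaves $\Lambda$. Let $\cK_a$ be the direct image of $\Lambda$ under the $\ell^a$-th power map of $\bG_m$. Then
\begin{equation}\label{One-Variable}
\cL_\fa\cong\xi_i^*\cK_a\quad{\rm for}\quad\fa=(u_i^{\ell^a},\ u_j\ (j\neq i)).
\end{equation}

We consider functors $\Phi$ from sheaves on the torus to $D(\Lambda)$ which are composed of inverse images, tensor products with a fixed bounded complex, nearby cycles, and direct images (with or without supports) under quasi-compact morphisms. They have finite cohomological dimension and commute with direct sums. They therefore satisfy the projection formula
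\begin{equation}
\Phi(\cL_\fa)\otimes^L_{R/\fa}R/\fb\xrightarrow{\sim}\Phi(\cL_\fb)\quad(\fa\subset\fb).
\end{equation}
Assume that $\Phi(\Lambda)$ has finite total dimension. By the usual passage to the limit \cite[XV, \S 3.3]{SGA5}, the complex
\begin{equation}
M(\Phi)=R\varprojlim_\fa\Phi(\cL_\fa)
\end{equation}
is perfect over $R$ and satisfies $M(\Phi)\otimes^L_RR/\fa\cong\Phi(\cL_\fa)$. This is the Mellin transform of \cite{GL}, with finite coefficients. We put
\begin{equation}
V(\Phi)=M(\Phi)\otimes_RE\quad{\rm and}\quad V^i(\Phi)=H^i(V(\Phi)).
\end{equation}
The construction takes place in the derived category of inverse systems. Hence Mayer--Vietoris and excision triangles give distinguished triangles for $M$ and $V$.

Let $f:X\to T$ be a morphism with $X$ quasi-compact, and $\cF$ an admissible complex on $X$. We write $V(X,\cF)$ for $V(\Phi)$ when $\Phi=R\Gamma(X,\cF\otimes f^*-)$, and $V_c(X,\cF)$ when $R\Gamma$ is replaced by $R\Gamma_c$. The same notation is used for constructible complexes on an algebraic torus.

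\begin{lem}\label{Algebra}
Let $\Phi$ be as in \ref{Mellin}, with $\Phi(\Lambda)$ of finite total dimension.
\begin{itemize}
\item[(i)] We have $\dim_EV^i(\Phi)\leq\dim_\Lambda H^i(\Phi(\Lambda))$ and $\chi(V(\Phi))=\chi(\Phi(\Lambda))$.
\item[(ii)] A morphism $\Phi\to\Phi'$ which is an isomorphism on $\Lambda$ induces an isomorphism $M(\Phi)\to M(\Phi')$.
\item[(iii)] If, for some $i$, the total dimension of $\Phi(\xi_i^*\cK_a)$ is bounded independently of $a$, then $V(\Phi)=0$.
\end{itemize}
\end{lem}

\begin{proof}
As $R$ is local, $M(\Phi)$ is represented by a complex of free modules whose term of degree $i$ has rank $\dim_\Lambda H^i(\Phi(\Lambda))$. This gives (i). Applied to a cone, it gives (ii).

For (iii), let $\mathfrak{p}=(u_j\ (j\neq i))$ and $R'=R/\mathfrak{p}=\Lambda[[u_i]]$. The complex $M(\Phi)\otimes^L_RR'$ is a direct sum of shifts of $R'$ and of torsion modules. By \eqref{One-Variable}, each free summand contributes $\ell^a$ to the total dimension of $\Phi(\xi_i^*\cK_a)$, so there is none. Thus the derived fiber of $M(\Phi)$ at $\mathfrak{p}$ vanishes. By Nakayama's lemma, $M(\Phi)_{\mathfrak{p}}=0$, whence $V(\Phi)=0$.
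\end{proof}

The next lemma is due to Gabber and Loeser \cite[\S 2.3]{GL}. We include a proof for our coefficients.

\begin{lem}\label{GL}
Let $\kappa$ be $k$ or $C$, and $\cG\in D^b_c(\bG^n_{m,\kappa},\Lambda)$. Then $V_c(\bG^n_{m,\kappa},\cG)\to V(\bG^n_{m,\kappa},\cG)$ is an isomorphism. If $\cG$ is perverse, both sides are concentrated in degree $0$.
\end{lem}

\begin{proof}
Let $j:\bG_m^n\to(\bP^1)^n$ be the inclusion. The cone of our map is an iterated extension of the $V(\Phi_W)$, where $W$ runs over the torus orbits in the boundary and
\begin{equation}
\Phi_W=R\Gamma_c(W,Rj_*(\cG\otimes-)).
\end{equation}
By symmetry, assume that $\xi_1=0$ on $W$. Let $\cG'$ be the derived direct image of $\cG$ on $\bG_m\times(\bP^1)^{n-1}$, and $\psi(\cG')$ its nearby cycles with respect to $\xi_1$. They are constructible \cite[Th. finitude, 3.2]{SGA4demi}. Denoting by $I_a$ the absolute Galois group of $\kappa((\xi_1^{1/\ell^a}))$, we have
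\begin{equation}\label{GL-2}
\Phi_W(\xi_1^*\cK_a)=R\Gamma(I_a,R\Gamma_c(W,\psi(\cG'))).
\end{equation}
The group $I_a$ is an extension of $\bZ_\ell$ by a profinite group of order prime to $\ell$. So the total dimension of \eqref{GL-2} is at most twice that of $R\Gamma_c(W,\psi(\cG'))$, and $V(\Phi_W)=0$ by \ref{Algebra}(iii).

If $\cG$ is perverse, Artin's theorem gives $H^i(\bG^n_m,\cG)=0$ for $i>0$ and $H^i_c(\bG^n_m,\cG)=0$ for $i<0$. We conclude by \ref{Algebra}(i).
\end{proof}

\section{The localization formula}\label{Section-Localization}

\subsection{}\label{Critical}
In this section, an \textit{interval} is a nonempty closed bounded interval of $\bR$ with endpoints in $\Gamma$, possibly reduced to a point. Let $X$ be a quasi-compact rigid space and $g$ a unit on $X$. For an interval $I=[b,b']$, let $X(I)$ be the quasi-compact open subset defined by $b\leq v(g)\leq b'$.

We say that a finite set $S\subset\Gamma$ \textit{controls} a complex $\cF$ on $X$ if the following two conditions hold.
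\begin{itemize}
\item[(A)] For all intervals $J\subset I$ such that $I-J$ does not meet $S$, the maps
\begin{equation*}
R\Gamma_c(X(J),\cF)\to R\Gamma_c(X(I),\cF)\quad{\rm and}\quad R\Gamma(X(I),\cF)\to R\Gamma(X(J),\cF)
\end{equation*}
are isomorphisms.
\item[(B)] For every $c\in\Gamma-S$, the total dimensions of $R\Gamma_c(X(c),\cF\otimes g^*\cK_a)$ and $R\Gamma(X(c),\cF\otimes g^*\cK_a)$ are bounded independently of $a$.
\end{itemize}
Any larger finite set then controls $\cF$ as well.

\begin{lem}\label{Curves}
Let $U$ be a smooth affinoid curve and $h$ a unit on $U$. Then the constant sheaf $\Lambda$ is controlled by some finite set.
\end{lem}

\begin{proof}
By \ref{Facts}(b), it is enough to treat $R\Gamma$, which we may compute on the Berkovich space of $U$ \cite[8.3.5]{Hub96}. By the semi-stable reduction theorem \cite{BL, BPR}, this space contains a finite set of points of type $2$ whose complement is a disjoint union of open discs and of finitely many open annuli. Let $S$ be the set of values of $v(h)$ at these points.

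On each of the discs, $v(h)$ is constant with value in $S$. On each of the annuli, we have
\begin{equation}\label{Curves-1}
h=\alpha t^e(1+\varepsilon),\quad\alpha\in C^\times,\quad e\in\bZ,\quad|\varepsilon|<1,
\end{equation}
where $t$ is a coordinate. The limits of $v(h)$ at the two ends lie in $S$. Consequently, if an interval $I$ does not meet $S$, then $U(I)$ is a finite disjoint union of closed annuli on which $e\neq0$. For $J\subset I$, the subset $U(J)$ consists of one closed sub-annulus of each of them. Restriction from an annulus to a sub-annulus is an isomorphism on cohomology, so (A) holds for such $I$.

For general $I$, we enlarge $J$ on one side at a time. By symmetry, take $J=[b_0,b]$ and $I=[b_0,b']$, with $S\cap\,]b,b']=\emptyset$. Let $b''\in\Gamma\cap\,]b,b']$. The case just treated, together with the Mayer--Vietoris sequence for the cover of $U(I)$ by $U([b_0,b''])$ and $U([b'',b'])$, shows that
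\begin{equation}
R\Gamma(U(I),\Lambda)\to R\Gamma(U([b_0,b'']),\Lambda)
\end{equation}
is an isomorphism. As $b''$ tends to $b$, the $U([b_0,b''])$ form a fundamental system of neighborhoods of $U(J)$ in the Berkovich space of $U(I)$. The colimit of their cohomology is therefore that of $U(J)$ \cite[4.3.4, 4.3.5]{Ber93}. This proves (A).

Finally, for $c\notin S$, the space $U(c)$ is a finite union of circles on which \eqref{Curves-1} holds with $e\neq0$. Since $1+\varepsilon$ has an $\ell^a$-th root, the cover of such a circle defined by $h^{1/\ell^a}$ is a union of $\gcd(e,\ell^a)$ circles. Its cohomology has total dimension at most $2|e|$, which proves (B).
\end{proof}

\begin{prop}\label{Control}
Let $X$ be a quasi-compact rigid space and $g$ a unit on $X$. Every admissible complex on $X$ is controlled by some finite set.
\end{prop}

\begin{proof}
The complexes controlled by some finite set form a thick triangulated subcategory, and conditions (A) and (B) are compatible with proper direct images. We may thus assume that $X$ is smooth of pure dimension and that $\cF$ is a lisse sheaf. By \ref{Facts}(b), applied also to $\cF^\vee$, it is enough to treat $R\Gamma_c$.

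We first reduce to the case where $g:X\to\bG_m^{\rm an}$ is smooth. Let $D$ be the closed unit disc, with coordinate $w$, and let $\varpi\in\m_C-\{0\}$. Put
\begin{equation}
X'=X\times D\quad{\rm and}\quad g'=g\cdot(1+\varpi w).
\end{equation}
The map $(\mathrm{pr}_X,g'):X'\to X\times\bG_m^{\rm an}$ is an open immersion, so $g'$ is smooth. We have $X'(I)=X(I)\times D$. Since $1+\varpi w$ has $\ell^a$-th roots, $g'^*\cK_a$ is the pull-back of $g^*\cK_a$. Since $R\,\mathrm{pr}_{X!}\Lambda=\Lambda[-2]$, replacing $(X,g)$ by $(X',g')$ only shifts the complexes under consideration.

Now assume that $g$ is smooth, and let $A$ be a closed annulus containing its image. There are spectral sequences, functorial in $I$,
\begin{equation}
H^i_c(A(I),R^jg_!\cF\otimes\cK_a)\Rightarrow H^{i+j}_c(X(I),\cF\otimes g^*\cK_a).
\end{equation}
The sheaves $R^jg_!\cF$ are constructible by \ref{Facts}(a), and finitely many of them are nonzero. So it is enough to prove the statements of (A) and (B) on $R\Gamma_c$ for a constructible sheaf $\cG$ on $A$.

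By \ref{Facts}(a), there is an exact sequence
\begin{equation}
0\to\cN\to h_{3!}\Lambda\to h_{2!}\Lambda\to h_{1!}\Lambda\to h_{0!}\Lambda\to\cG\to0,
\end{equation}
where each $h_j:U_j\to A$ is \'etale and $U_j$ is affinoid. Let $\cP$ be the complex formed by the $h_{j!}\Lambda$, placed in degrees $-j$. We have
\begin{equation}
R\Gamma_c(A(I),h_{j!}\Lambda\otimes\cK_a)=R\Gamma_c(U_j(I),h_j^*\cK_a).
\end{equation}
Hence the statements hold for $\cP$, with $S$ the union of the four sets given by \ref{Curves}. On a curve, $R\Gamma_c$ has cohomological dimension at most $2$ \cite[5.5.8]{Hub96}. The triangle $\cN[3]\to\cP\to\cG$ then shows that
\begin{equation}
H^i_c(A(I),\cP\otimes\cK_a)\xrightarrow{\sim}H^i_c(A(I),\cG\otimes\cK_a)\quad{\rm for}\quad i\geq0.
\end{equation}
The statements for $\cG$ follow.
\end{proof}

\begin{thm}\label{Localization}
Let $X$ be a quasi-compact rigid space, $f:X\to T$ any morphism and $\cF$ an admissible complex on $X$. Then $V_c(X_x,\cF)$ and $V(X_x,\cF)$ vanish for all but finitely many $x\in\Gamma^n$. For every polyhedron $Q$, the canonical maps
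\begin{equation}\label{Localization-1}
\bigoplus_{x\in Q\cap\Gamma^n}V_c(X_x,\cF)\to V_c(X_Q,\cF),\qquad V(X_Q,\cF)\to\bigoplus_{x\in Q\cap\Gamma^n}V(X_x,\cF)
\end{equation}
are isomorphisms.
\end{thm}

\begin{proof}
The space $(X_Q)_x$ is $X_x$ if $x\in Q$ and is empty otherwise. It is therefore enough to treat the case $X_Q=X$. We write the argument for $V$; for $V_c$, reverse the arrows.

Fix $i$ and put $g=f^*\xi_i$. By \ref{Control}, some set $S=\{c_1<\cdots<c_s\}$ controls $\cF$. Enlarging it, we may assume that $X=X([c_1,c_s])$. By (B) and \ref{Algebra}(iii), we have
\begin{equation}\label{Localization-2}
V(X(c),\cF)=0\quad{\rm for}\quad c\in\Gamma-S.
\end{equation}
Choose $e_0<c_1<e_1<\cdots<c_s<e_s$ in $\Gamma$. The open subsets $X([e_{j-1},e_j])$ cover $X$. Two consecutive ones meet along some $X(e_j)$, and there are no other intersections. By \eqref{Localization-2} and the Mayer--Vietoris sequence, the first map in
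\begin{equation}
V(X,\cF)\to\bigoplus_{j=1}^sV(X([e_{j-1},e_j]),\cF)\to\bigoplus_{j=1}^sV(X(c_j),\cF)
\end{equation}
is an isomorphism. So is the second, by (A) and \ref{Algebra}(ii). In view of \eqref{Localization-2}, restriction thus gives
\begin{equation}\label{Localization-4}
V(X,\cF)\xrightarrow{\sim}\bigoplus_{c\in\Gamma}V(X(c),\cF).
\end{equation}

Apply \eqref{Localization-4} to $X$ with $i=1$. Each $X(c)$ is quasi-compact and $\cF$ is admissible on it, so we can apply \eqref{Localization-4} to it with $i=2$, and so on. After $n$ steps we obtain \eqref{Localization-1}. Almost all summands vanish because $V(X,\cF)$ has finite total dimension.
\end{proof}

\section{Positivity and projectivity of nearby cycles}\label{Section-Positivity}

\begin{lem}\label{Supports}
Let $\fX$ be an affine formal scheme, $\cF$ a bounded complex on its generic fiber, and $\fU\subset\fX$ an open subset with generic fiber $U$. There are isomorphisms
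\begin{equation}
R\Gamma_c(U,\cF)\cong R\Gamma_c(\fU_k,R\Psi(\cF))\quad{\rm and}\quad R\Gamma(U,\cF)\cong R\Gamma(\fU_k,R\Psi(\cF)),
\end{equation}
functorial in $\fU$ and $\cF$, and compatible with the maps $R\Gamma_c\to R\Gamma$.
\end{lem}

\begin{proof}
The functor $R\Psi$ commutes with direct images. Embedding $\fX$ as a closed formal subscheme of a formal affine space, we may therefore assume that there is an open immersion $j$ of $\fU$ into a formal projective space. We have $R\Psi\circ Rj_*=Rj_*\circ R\Psi$, and $R\Psi\circ j_!=j_!\circ R\Psi$ by \ref{Facts}(d). The lemma follows by taking global sections on the projective space.
\end{proof}

\subsection{}\label{Psi-x}
Let $x\in\Gamma^n$ and choose $t\in T(C)$ with $v(t)=x$. The coordinates $z_i=\xi_i/t_i$ identify $T_x$ with the generic fiber of $\Spf\cO_C\{z_1^{\pm1},\ldots,z_n^{\pm1}\}$. We denote the associated nearby cycles functor by $R\Psi_x$. A choice of compatible $\ell$-power roots of $t$ identifies $\cL_\fa$ with the Kummer sheaf in the coordinates $z_i$, which is lisse on the formal model. Hence
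\begin{equation}
R\Psi_x(\cF\otimes\cL_\fa)\cong R\Psi_x(\cF)\otimes\cL_\fa.
\end{equation}
If $\cF$ is admissible on $T_x$, then $R\Psi_x(\cF)$ is constructible \eqref{Admissible-Properties}. Lemmas \ref{Supports} and \ref{GL} then give
\begin{equation}\label{Psi-x-2}
V_c(T_x,\cF)\xrightarrow{\sim}V(T_x,\cF)\cong V(\bG^n_{m,k},R\Psi_x(\cF)).
\end{equation}
We put
\begin{equation}
\mu_\cF(x)=\chi(T_x,\cF)=\chi(\bG^n_{m,k},R\Psi_x(\cF)).
\end{equation}

\subsection{}\label{Condition-P}
We say that a complex $\cF$ on a quasi-compact rigid space $X$ is \textit{of perverse type} in either of the following cases.
\begin{itemize}
\item[(1)] $\cF=h_*\cG[d]$, where $h:Y\to X$ is finite, $Y$ is smooth of pure dimension $d$ and $\cG$ is lisse.
\item[(2)] $C$ has characteristic $0$ and $\cF$ is a Zariski-constructible perverse sheaf.
\end{itemize}
Such a complex is admissible \eqref{Admissible-Properties}. The condition is preserved by finite direct images and by restriction to quasi-compact open subsets. Theorem \ref{Intro-Main} is case (1) of the next statement.

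\begin{thm}\label{Main}
Let $P$ be a polytope, $\cF$ a complex of perverse type on $T_P$ and $Q\subset P$ a polyhedron. The maps
\begin{equation}\label{Main-1}
V_c(T_Q,\cF)\to V(T_Q,\cF)\to\bigoplus_{x\in Q\cap\Gamma^n}V(T_x,\cF)
\end{equation}
are isomorphisms, and all these complexes are concentrated in degree $0$. The function $\mu_\cF$ is nonnegative with finite support, and
\begin{equation}\label{Main-2}
\chi_c(T_Q,\cF)=\chi(T_Q,\cF)=\sum_{x\in Q\cap\Gamma^n}\mu_\cF(x).
\end{equation}
\end{thm}

\begin{proof}
Consider the maps
\begin{equation}
\bigoplus_xV_c(T_x,\cF)\to V_c(T_Q,\cF)\to V(T_Q,\cF)\to\bigoplus_xV(T_x,\cF).
\end{equation}
The outer two are isomorphisms by \ref{Localization}. As the $T_x$ are disjoint, the composite of all three is the direct sum of the isomorphisms \eqref{Psi-x-2}. So the middle map is an isomorphism.

It remains to see that $V^i(T_x,\cF)=0$ for $i\neq0$. In case (2), $R\Psi_x(\cF)$ is perverse by \ref{Facts}(e), and we apply \ref{GL}. In case (1), $Y_x$ is a smooth affinoid of pure dimension $d$. By \ref{Facts}(c) and (b), we have $H^i(T_x,\cF)=0$ for $i>0$ and $H^i_c(T_x,\cF)=0$ for $i<0$. By \ref{Algebra}(i), the same vanishing holds for $V^i$ and $V^i_c$, and these spaces are isomorphic by \eqref{Psi-x-2}.

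Finally, \ref{Algebra}(i) gives $\mu_\cF(x)=\dim_EV^0(T_x,\cF)$, as well as \eqref{Main-2}.
\end{proof}

\subsection{}\label{Corner}
Let $\fX$ be an affine formal scheme with generic fiber $X$, and write $n=r+s$. Suppose given functions $f_0,\ldots,f_r$ and units $g_1,\ldots,g_s$ on $\fX$ such that
\begin{equation}
f_0\cdots f_r=\varpi\in\m_C-\{0\}.
\end{equation}
Let $Z$ be the closed subscheme of $\fX_k$ defined by $f_0,\ldots,f_r$. We assume that $(g_1,\ldots,g_s):Z\to\bG^s_{m,k}$ is \textit{finite}. The setting of Theorem \ref{Intro-Nearby} is the case where $s=0$ and $Z$ has a single point.

Put $f=(f_1,\ldots,f_r,g_1,\ldots,g_s):X\to T$. For $x\in\bR^r\times\{0\}$, put $x_0=v(\varpi)-x_1-\cdots-x_r$. Let $\Delta\subset\bR^r\times\{0\}$ be the simplex where $x_0,\ldots,x_r\geq0$. Let $\Delta^\circ$ be the subset where all these inequalities are strict, and $\partial\Delta=\Delta-\Delta^\circ$.

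\begin{thm}\label{Nearby-Sign}
With the notation of \ref{Corner}, the morphism $X_x\to T_x$ is finite for every $x\in\Delta^\circ\cap\Gamma^n$. For every complex $\cF$ of perverse type on $X$, we have
\begin{equation}\label{Nearby-Sign-1}
\chi_c(Z,R\Psi(\cF))=\sum_{x\in\Delta^\circ\cap\Gamma^n}\chi(X_x,\cF),
\end{equation}
and every term of this sum is nonnegative.
\end{thm}

\begin{proof}
The $f_i$ and $g_j$ define a morphism from $\fX$ to
\begin{equation}
\mathfrak{T}=\Spf\cO_C\{\xi_0,\ldots,\xi_r,\xi_{r+1}^{\pm1},\ldots,\xi_n^{\pm1}\}/(\xi_0\cdots\xi_r-\varpi),
\end{equation}
which is a formal model of $T_\Delta$. Let $x\in\Delta^\circ\cap\Gamma^n$ and let $\mathfrak{T}_x$ be the model of $T_x$ in \ref{Psi-x}. The inclusion $T_x\subset T_\Delta$ extends to a morphism $\mathfrak{T}_x\to\mathfrak{T}$, and $\xi_0,\ldots,\xi_r$ vanish on the special fiber of $\mathfrak{T}_x$. So the special fiber of $\fX\times_{\mathfrak{T}}\mathfrak{T}_x\to\mathfrak{T}_x$ is
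\begin{equation}
\bG^r_{m,k}\times Z\to\bG^r_{m,k}\times\bG^s_{m,k},
\end{equation}
which is finite. A morphism of formal schemes over $\cO_C$ with finite special fiber is finite. Passing to generic fibers, $X_x\to T_x$ is finite. By \ref{Main}, applied to the direct image of $\cF|_{X_x}$, we get $\chi_c(X_x,\cF)=\chi(X_x,\cF)\geq0$.

We have $X=X_\Delta$. The generic fiber of $\fX-Z$ is the union of the loci $|f_i|=1$, that is $X_{\partial\Delta}$. By \ref{Supports}, there is a distinguished triangle
\begin{equation}
R\Gamma_c(X_{\partial\Delta},\cF)\to R\Gamma_c(X_\Delta,\cF)\to R\Gamma_c(Z,R\Psi(\cF)).
\end{equation}
By \ref{Localization} and \ref{Algebra}(i), the Euler characteristics of the first two terms are the sums of the $\chi_c(X_x,\cF)$ over $\partial\Delta$ and over $\Delta$. Their difference is \eqref{Nearby-Sign-1}.
\end{proof}

\subsection{}\label{Equivariant}
Let $X$ be smooth, quasi-compact and of pure dimension $d$, with a morphism $f:X\to T$. Let $\phi:Y\to X$ be a torsor under a finite group $G$, whose order may be divisible by $\ell$ and by the characteristic of $k$. Take $\Lambda=\bF_\ell$. The sheaf $\cA=\phi_*\bF_\ell$ is locally free of rank one over $\bF_\ell[G]$.

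Let $\Theta$ be the functor $R\Gamma(X_Q,-)$ or, in the setting of \ref{Corner}, the functor $R\Gamma_c(Z,R\Psi(-))$. For every right $\bF_\ell[G]$-module $N$, the projection formula gives
\begin{equation}\label{Equivariant-1}
N\otimes^L_{\bF_\ell[G]}\Theta(\cA)\cong\Theta(N\otimes_{\bF_\ell[G]}\cA).
\end{equation}
Hence $\Theta(\cA)$ has finite Tor-dimension. As its cohomology is finite, it is perfect. It thus has a class $[\Theta(\cA)]$ in the Grothendieck group of finitely generated projective $\bF_\ell[G]$-modules. We deduce its effectivity from the sign of Euler characteristics, by the method of \cite[\S 3.2]{Ram} and \cite[5.10]{Bah22}.

\begin{thm}\label{Projective}
For every $x\in\Gamma^n$ such that $X_x\to T_x$ is finite, there is a finitely generated projective $\bZ_\ell[G]$-module $\Sw_x$, unique up to isomorphism, such that
\begin{equation}
(-1)^d[R\Gamma(Y_x,\bF_\ell)]=[\Sw_x/\ell\Sw_x].
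\end{equation}
It vanishes for all but finitely many $x$. Moreover, the following hold.
\begin{itemize}
\item[(i)] If $X$ is finite over $T_P$, then $(-1)^d[R\Gamma(Y_Q,\bF_\ell)]$ is the class of the reduction of $\bigoplus_{x\in Q}\Sw_x$, for every polyhedron $Q\subset P$.
\item[(ii)] In the setting of \ref{Corner}, $(-1)^d[R\Gamma_c(Z,R\Psi(\phi_*\bF_\ell))]$ is the class of the reduction of $\bigoplus_{x\in\Delta^\circ}\Sw_x$.
\end{itemize}
\end{thm}

\begin{proof}
Let $N$ be a simple right module and $\Pi$ an indecomposable projective left module over $\bF_\ell[G]$. The space $N\otimes_{\bF_\ell[G]}\Pi$ is dual to $\Hom_{\bF_\ell[G]}(\Pi,N^\vee)$. So it is nonzero exactly when $\Pi$ is the projective envelope of $N^\vee$. A class in the Grothendieck group is therefore determined by the values of the linear forms $\dim(N\otimes_{\bF_\ell[G]}-)$. It is the class of a projective module exactly when these values are all nonnegative.

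By \eqref{Equivariant-1}, the value at $N$ of $(-1)^d[\Theta(\cA)]$ is $\chi(\Theta(\cF_N[d]))$, where $\cF_N$ is the lisse sheaf $N\otimes_{\bF_\ell[G]}\cA$. For $\Theta=R\Gamma(X_x,-)$, it is nonnegative by \ref{Main}, and zero for almost all $x$ by \ref{Localization}. There are finitely many $N$, and projective $\bF_\ell[G]$-modules lift uniquely to $\bZ_\ell[G]$ \cite[14.4]{Ser}. This proves the assertions on $\Sw_x$. Statements (i) and (ii) follow from \eqref{Main-2} and \eqref{Nearby-Sign-1}, applied to each $\cF_N[d]$.
\end{proof}

\begin{rem}\label{Dimension-One}
Let $\cF$ be a lisse sheaf on an annulus, in the setting of \cite{Bah22}, and let $t<t'$ be non-critical radii. Let $o$ be the node of the standard model of the sub-annulus with radii $t$ and $t'$. By \cite[1.3, 1.8, 1.9]{Bah22}, the increase of the slope of $\sw_{\rm AS}(\cF,\cdot)$ from $t$ to $t'$ is $-\chi(R\Psi(\cF)_o)$. So \eqref{Nearby-Sign-1} reads
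\begin{equation}
\frac{d}{dt}\sw_{\rm AS}(\cF,t')-\frac{d}{dt}\sw_{\rm AS}(\cF,t)=\sum_{t<x<t'}\mu_{\cF[1]}(x).
\end{equation}
In the interior of the annulus, $\mu_{\cF[1]}$ is thus the second derivative of the Swan conductor function.
\end{rem}

\begin{prop}\label{Hasse-Arf}
Assume that $C$ is the completed algebraic closure of a complete field $K$ with value group $\bZ$ and residue field $k$, and let $p$ be the characteristic exponent of $k$. Let $\cF$ be an admissible complex on $T_P$ which is defined over $K$. Then $\mu_\cF(x)\,x\in\bZ[1/p]^n$ for every $x\in P\cap\bQ^n$.
\end{prop}

\begin{proof}
Let $e$ be the order of $x$ in $(\bQ/\bZ[1/p])^n$, which is prime to $p$. We have to show that $e$ divides $\mu_\cF(x)$.

The group $\Aut(C/K)$ of continuous automorphisms acts on $T_x$ and on its model \eqref{Psi-x}, preserving $\cF$. An element $\sigma$ sends $z_i$ to $z_it_i/\sigma(t_i)$. By the theory of tame ramification, the group thus acts on $\bG^n_{m,k}$ through the translations by a cyclic subgroup $H$ of order $e$. Hence $H$ permutes the simple constituents of the perverse cohomology sheaves of $R\Psi_x(\cF)$, preserving their multiplicities. Enlarging $\Lambda$, we may assume that these constituents are absolutely simple.

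Let $\cG$ be one of them and $H'\subset H$ its stabilizer. As $H'$ is cyclic, $\cG$ admits an $H'$-equivariant structure after a further extension of $\Lambda$. It is then the pull-back of a perverse sheaf $\cG'$ on $\bG^n_{m,k}/H'$. The quotient map is a Galois \'etale cover of degree prime to $p$, so $\chi(\cG)=|H'|\,\chi(\cG')$ \cite[\S 2]{Ill}. The orbit of $\cG$ therefore contributes a multiple of $[H:H']\,|H'|=e$ to $\mu_\cF(x)$.
\end{proof}

\section{Constructible sheaves on an algebraic torus}

\subsection{}
In this section, $\bG=\bG^n_{m,C}$ and $j:\bG\to\bP^n_C$ is the standard embedding. We use the same letter for an algebraic complex and for its analytification. Analytification commutes with proper direct images and with direct images with compact supports \cite[3.7.2, 5.7.2]{Hub96}.

We also need the \textit{tubular neighborhood theorem}. Let $\mathcal{Y}$ be a proper scheme of finite presentation over $\cO_C$ and $\mathcal{Z}$ a closed subscheme of finite presentation. For $c\in\Gamma_{>0}$, let $N_c(\mathcal{Z})\subset\mathcal{Y}_C^{\rm an}$ be the open subset where the local equations of $\mathcal{Z}$ have valuation at least $c$. Then, for all large $c$,
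\begin{equation}\label{Tube}
R\Gamma(N_c(\mathcal{Z}),\Lambda)\xrightarrow{\sim}R\Gamma(\mathcal{Z}_C^{\rm an},\Lambda).
\end{equation}
This result goes back to Huber \cite[3.6]{Hub98}; see \cite{Ito} for arbitrary characteristic.

\begin{lem}\label{Generation}
The category $D^b_c(\bG,\Lambda)$ is generated, as a thick subcategory, by the $Rh_*\Lambda$ with $h:Y\to\bG$ projective and $Y$ smooth. In particular, its objects are admissible on every polyannulus.
\end{lem}

\begin{proof}
By induction on the dimension of the support, it is enough to treat $\iota_!\cG$, where $\iota:U\to\bG$ is a smooth connected locally closed subscheme and $\cG$ is lisse. We are free to shrink $U$.

An $\ell$-Sylow subgroup of the monodromy group of $\cG$ defines a finite \'etale cover $U'\to U$, of degree prime to $\ell$, on which $\cG$ is an iterated extension of constant sheaves. By Gabber's theorem \cite[X, 2.1]{ILO}, the normalization of $\overline U$ in $U'$ has a projective alteration $Y$ of degree prime to $\ell$, with $Y$ smooth. Let $h:Y\to\bG$ be the induced map and $\iota':h^{-1}(U)\to Y$ the inclusion. Shrinking $U$, we may assume that $h$ is finite and flat over $U$.

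The trace map makes $\iota_!\cG$ a direct summand of $Rh_*\iota'_!h^*\cG$, which is an iterated extension of copies of $Rh_*\iota'_!\Lambda$. The cone of $Rh_*\iota'_!\Lambda\to Rh_*\Lambda$ is supported on $\overline U-U$, so the induction hypothesis applies to it.
\end{proof}

\begin{thm}\label{Algebraic}
Let $\cF\in D^b_c(\bG,\Lambda)$.
\begin{itemize}
\item[(i)] The complex $V_c(T_x,\cF)$ vanishes for all but finitely many $x\in\Gamma^n$, and the canonical map
\begin{equation}\label{Algebraic-1}
\bigoplus_{x\in\Gamma^n}V_c(T_x,\cF)\to V_c(\bG,\cF)
\end{equation}
is an isomorphism. In particular, $\chi(\bG,\cF)=\sum_x\mu_\cF(x)$.
\item[(ii)] If $\cF$ is perverse, every summand is concentrated in degree $0$, and $\mu_\cF\geq0$.
\item[(iii)] Let $\cF'\in D^b_c(\bG,\Lambda)$ and $\cF*\cF'=Rm_!(\cF\boxtimes\cF')$, where $m$ is the group law. The K\"unneth isomorphism
\begin{equation}\label{Algebraic-2}
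V_c(\bG,\cF)\otimes_EV_c(\bG,\cF')\xrightarrow{\sim}V_c(\bG,\cF*\cF')
\end{equation}
respects the gradings \eqref{Algebraic-1}. In particular, $\mu_{\cF*\cF'}$ is the convolution of $\mu_\cF$ and $\mu_{\cF'}$.
\end{itemize}
\end{thm}

\begin{proof}
(i)\quad Let $\mathcal{B}\subset\bP^n_{\cO_C}$ be the union of the coordinate hyperplanes, and $N_c=N_c(\mathcal{B})$. Putting $x_0=0$, let $P_c\subset\bR^n$ be the simplex
\begin{equation}
x_1+\cdots+x_n-(n+1)x_i\leq c\quad(0\leq i\leq n).
\end{equation}
Then $\bP^{n,{\rm an}}_C$ is the union of the open subsets $T_{P_c}$ and $N_c$, which meet along $T_{\partial P_c}$. The interiors $P_c^\circ$ exhaust $\bR^n$.

We claim that $R\Gamma(N_c,j_!\cF)=0$ for large $c$. By \ref{Generation}, we may assume that $\cF=Rh_*\Lambda$ with $h:Y\to\bG$ projective. Extend $h$ to a projective morphism $\overline h:\mathcal{Y}\to\bP^n_{\cO_C}$ with $\mathcal{Y}$ flat over $\cO_C$, and put $\mathcal{Z}=\overline h^{-1}(\mathcal{B})$. Then $R\Gamma(N_c,j_!\cF)$ is the fiber of the map \eqref{Tube}, whence the claim.

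By d\'evissage, the claim holds for all the $\cF\otimes\cL_\fa$, with the same range of $c$. The Mayer--Vietoris sequence then gives a distinguished triangle
\begin{equation}
V_c(\bG,\cF)\to V(T_{P_c},\cF)\to V(T_{\partial P_c},\cF).
\end{equation}
By \ref{Localization}, restriction therefore induces an isomorphism
\begin{equation}\label{Algebraic-5}
V_c(\bG,\cF)\xrightarrow{\sim}\bigoplus_{x\in P_c^\circ\cap\Gamma^n}V(T_x,\cF).
\end{equation}
As this holds for all large $c$, only finitely many $V(T_x,\cF)$ are nonzero, and the sum may be taken over all of $\Gamma^n$. The composite of \eqref{Algebraic-1} and \eqref{Algebraic-5} is the direct sum of the isomorphisms \eqref{Psi-x-2}. So \eqref{Algebraic-1} is an isomorphism. The formula for $\chi$ follows from \ref{Algebra}(i) and \ref{GL}.

(ii)\quad This follows from (i), since $V_c(\bG,\cF)$ is concentrated in degree $0$ by \ref{GL}.

(iii)\quad The isomorphism \eqref{Algebraic-2} is given by the external product and the identity $m^*\cL_\fa=\cL_\fa\boxtimes_{R/\fa}\cL_\fa$. Since $T_x\times T_{x'}$ is an open subset of $m^{-1}(T_{x+x'})$, the restriction of \eqref{Algebraic-2} to $V_c(T_x,\cF)\otimes_EV_c(T_{x'},\cF')$ factors through $V_c(T_{x+x'},\cF*\cF')$. This is the assertion.
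\end{proof}

Together with \eqref{Psi-x-2}, this proves Theorem \ref{Intro-Algebraic}. In mixed characteristic, it shows that wild ramification along the special fiber may move the measure $\mu$, but cannot change its total mass.

\begin{cor}
Assume that $C$ has characteristic $0$. Let $X$ be a smooth variety of pure dimension $d$, $f:X\to\bG$ a finite morphism and $\cF$ a lisse sheaf on $X$. For every polyhedron $Q$, we have
\begin{equation}
0\leq(-1)^d\chi(X^{\rm an}_Q,\cF)\leq\rk(\cF)\cdot|\chi(X)|,
\end{equation}
with equality on the right when $Q$ is large enough. At most $\rk(\cF)\cdot|\chi(X)|$ points $x\in\Gamma^n$ satisfy $\chi(X^{\rm an}_x,\cF)\neq0$.
\end{cor}

\begin{proof}
In characteristic $0$, we have $\chi(X,\cF)=\rk(\cF)\,\chi(X)$ \cite[\S 2]{Ill}. Apply \ref{Main} and \ref{Algebraic} to $f_*\cF[d]$.
\end{proof}

\end{document}
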